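\documentclass[11pt]{article}
\usepackage{amsthm,amsmath,amssymb,framed,bbm,a4wide}
\usepackage[colorlinks,citecolor=blue,urlcolor=blue]{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\eps}{\varepsilon}
\newcommand{\inr}[1]{\langle #1 \rangle}
\newcommand{\IND}{\mathbbm{1}}
\newcommand{\Tr}{\mathrm{Tr}}
\newcommand{\HS}{\mathrm{HS}}
\newcommand{\rk}{\mathbf{r}}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Definition}[Theorem]{Definition}
\newtheorem{Remark}[Theorem]{Remark}
\newtheorem{Example}[Theorem]{Example}
\numberwithin{equation}{section}

\begin{document}

\title{Covariance estimation at the gaussian benchmark\\ and the exact price of heavy tails}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $X$ be a centred random vector in $\R^d$ with covariance $\Sigma$, and let $G$ be the centred gaussian matrix that has the same covariance as $X\otimes X$. Under an $L_4-L_2$ norm equivalence with constant $L$, we show that $\Sigma$ can be estimated from $N$ observations as accurately as if $X\otimes X$ were gaussian, up to a factor $c(L)$. The leading term of the error in the operator norm is $\E\|G\|/\sqrt N$, which may be smaller than the known effective rank bounds by a power of $d$, and the deviation term is governed by the weak variance.

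The factor cannot be made absolute, and we determine its order: it is $\sqrt{\log K/\log\log K}$, where $K=\min\{L,N,d\}$.
\end{abstract}

\section{Introduction}

Given independent copies $X_1,\dots,X_N$ of a centred random vector $X\in\R^d$, one would like to approximate $\Sigma=\E(X\otimes X)$ in the operator norm $\|\ \|$, with confidence $1-\delta$, while assuming as little as possible about the tails of $X$. Our standing assumption is that $\E\|X\|_2^4<\infty$. The eigenvalues of $\Sigma$ are denoted by $\lambda_1\ge\lambda_2\ge\dots$, with $\lambda_m=0$ for $m>d$.

\begin{Definition}
The vector $X$ satisfies an \emph{$L_4-L_2$ norm equivalence} with constant $L\ge1$ if $\E\inr{X,u}^4\le L^4(\E\inr{X,u}^2)^2$ for all $u\in\R^d$. The \emph{effective rank}, the \emph{matrix variance} and the \emph{weak variance} are
\[
\rk(\Sigma)=\frac{\Tr(\Sigma)}{\|\Sigma\|},\qquad
\sigma^2=\|\E(X\otimes X-\Sigma)^2\|,\qquad
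R_X^2=\sup_{u,v\in S^{d-1}}\mathrm{Var}\bigl(\inr{X,u}\inr{X,v}\bigr).
\]
\end{Definition}

Our starting point is the following result of Mendelson and Zhivotovskiy.

\begin{Theorem}[\cite{MZ}]\label{thm:MZ}
If $N\ge c'(L)(\rk(\Sigma)\log\rk(\Sigma)+\log(1/\delta))$, there is an estimator for which, with probability at least $1-\delta$,
\[
\|\hat\Sigma-\Sigma\|\le c(L)\left(\|\Sigma\|\sqrt{\frac{\rk(\Sigma)\log\rk(\Sigma)}{N}}+R_{\tilde X}\sqrt{\frac{\log(1/\delta)}{N}}\right),
\]
where $\tilde X$ is a truncation of $X$.
\end{Theorem}

The logarithm was later removed by Abdalla and Zhivotovskiy and by Oliveira and Rico, with $\|\Sigma\|$ in place of the weak variance. They also allow the sample to be \emph{$\eta$-corrupted}: an adversary who sees it may replace up to $\eta N$ of its points. To our knowledge, theirs is the best available estimate.

\begin{Theorem}[\cite{AZ,OR}]\label{thm:AZ}
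If $N\ge c'(L)(\rk(\Sigma)+\log(1/\delta))$ and $\eta$ is small enough, there is an estimator for which, with probability at least $1-\delta$,
\[
\|\hat\Sigma-\Sigma\|\le c(L)\|\Sigma\|\left(\sqrt{\frac{\rk(\Sigma)}{N}}+\sqrt{\frac{\log(1/\delta)}{N}+\eta}\right).
\]
\end{Theorem}

Theorem \ref{thm:AZ} is sharp when $X$ is gaussian. For other distributions it can be very far from the truth, even if $L$ is an absolute constant (see Example \ref{ex}).

\subsection{The gaussian benchmark}

Let $G$ be the centred gaussian symmetric matrix whose covariance is that of $X\otimes X$. For $\delta\le1/4$, the $(1-\delta)$-quantile of $\|G\|/\sqrt N$ is of the order of
\begin{equation}\label{eq:bench}
\frac{\E\|G\|}{\sqrt N}+R_X\sqrt{\frac{\log(1/\delta)}{N}}.
\end{equation}
By the local asymptotic minimax theorem \cite[Theorem 25.21]{vdV}, as $N\to\infty$ no procedure does better than that uniformly in a neighbourhood of the law of $X$. Thus \eqref{eq:bench} measures the difficulty of the problem \emph{at the given distribution}. It was conjectured in \cite[Section 1.1]{MZ} that a gaussian strong-weak bound is attainable in a general mean estimation problem, and \eqref{eq:bench} is that bound for the mean of $X\otimes X$.

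The known results fall short of \eqref{eq:bench} in different ways. The estimator of Lugosi and Mendelson \cite{LM} incurs the expected error of the empirical mean as well. The one of Bartl and Mendelson \cite{BM} requires the relevant $L_2$ distances to be known up to a constant. Minsker's estimator \cite{Min} has an error of order $\sigma\sqrt{\log(d/\delta)/N}$. Finally, Theorems \ref{thm:MZ} and \ref{thm:AZ} replace $\E\|G\|$ by its worst possible value given $\Sigma$ and $L$. To compare these quantities, note that
\begin{equation}\label{eq:compare}
R_X\le\sigma\lesssim\E\|G\|,\qquad \sigma\le L^2\|\Sigma\|\sqrt{\rk(\Sigma)},\qquad R_X\le L^2\|\Sigma\|.
\end{equation}
Indeed, $\sigma^2=\|\E G^2\|\le\E\|G\|^2\lesssim(\E\|G\|)^2$, and the rest follows from the Cauchy--Schwarz inequality.

\subsection{From the benchmark to covariance estimation}

For $K\ge16$ set
\[
\ell(K)=\sqrt{\frac{\log K}{\log\log K}}.
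\]

\begin{Theorem}\label{thm:main}
There is an absolute constant $C$ for which the following holds. Let $0<\delta\le1/2$, $N\ge C\log(1/\delta)$, $0\le\eta\le1/16$ and $K\ge16$. There is a procedure, depending only on $\delta$, $\eta$ and $K$, that receives an $\eta$-corrupted sample and returns a matrix $\hat\Sigma$ with these properties.
\begin{description}
\item{(1)} If $K\ge\min\{L,N,d\}$, then with probability at least $1-\delta$,
\[
\|\hat\Sigma-\Sigma\|\le C\left(\ell(K)\frac{\E\|G\|}{\sqrt N}+R_X\sqrt{\frac{\log(1/\delta)}{N}+\eta}\right).
\]
\item{(2)} If $K=16$, then whatever $L$ is, with probability at least $1-\delta$,
\[
\|\hat\Sigma-\Sigma\|\le C\left(\frac{\sigma+L^2\max_{m\ge1}\sqrt m\,\lambda_{m+1}}{\sqrt N}+R_X\sqrt{\frac{\log(1/\delta)}{N}+\eta}\right).
\]
\end{description}
\end{Theorem}

With $K=\max\{L,16\}$, part (1) establishes \eqref{eq:bench} under an $L_4-L_2$ norm equivalence, and no condition ties $N$ to the effective rank. With $K=N$ it applies to every $X$ that has a fourth moment. In part (2) the procedure knows nothing about $X$. The numerator there is at most $2L^2\min\{\sigma,\|\Sigma\|\sqrt{\rk(\Sigma)}\}$, by \eqref{eq:compare} and Lemma \ref{lem:basic}(c) below. Hence (2) contains Theorem \ref{thm:AZ} with $c(L)\sim L^2$. For the comparison with Theorem \ref{thm:MZ}, see Remark \ref{rem:trunc}.

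One would naturally hope to remove $\ell(K)$ and obtain \eqref{eq:bench} with an absolute constant. That is impossible, and $\ell(K)$ is the correct factor for all values of $L$, $N$ and $d$.

\begin{Theorem}\label{thm:lower}
There are absolute constants $c>0$ and $K_0$ for which the following holds. If $K=\min\{L,N,d\}\ge K_0$, then for every estimator $\hat\Sigma$ there is a symmetric random vector $X\in\R^d$, satisfying an $L_4-L_2$ norm equivalence with constant $L$, such that with probability at least $1/2$ and with no corruption,
\[
\|\hat\Sigma-\Sigma\|\ge c\,\ell(K)\frac{\E\|G\|}{\sqrt N}.
\]
\end{Theorem}

The gaussian rate was recently shown to fail for mean estimation in $\ell_p^d$, in a regime where $N\lesssim\log d$ \cite{ACHLZ}. Theorem \ref{thm:lower} shows that for covariance estimation the failure occurs for arbitrarily large $N$. Its proof hides one coordinate among many less active ones, in the spirit of an example from \cite{DKRZ}.

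\vskip0.3cm
As in \cite{MZ}, the estimator applies the median-of-means method of \cite{LM} to truncated vectors. The truncation level is selected by a variant of Lepski's method (cf.\ \cite{Min}). The main new ingredient is Lemma \ref{lem:reduce}, which says that up to absolute constants only the first $K^{C}$ principal directions matter. Its proof borrows three ideas: doubly exponential blocks from \cite{LHY}, the separate treatment of strongly correlated sample points from \cite{Tik}, and the splitting of a random matrix into creation and annihilation operators, as in \cite{BKNPW}. For the remaining directions we use Tropp's idea \cite{Tropp26} of deriving a gaussian comparison from Stahl's theorem.

\vskip0.3cm
We write $a\lesssim b$ if $a\le Cb$ for an absolute constant $C$, and $a\sim b$ if also $b\lesssim a$. The Hilbert--Schmidt norm is $\|\ \|_{\HS}$, and $(\eps_i)$ are independent random signs, independent of everything else. The symmetrization, contraction, L\'evy and Sudakov inequalities are used in their standard forms \cite{LT}.

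\section{Proof of Theorem \ref{thm:main}}

Let $e_1,\dots,e_d$ be orthonormal eigenvectors of $\Sigma$ that correspond to $\lambda_1,\dots,\lambda_d$, and set $\mathcal E=\{\|X\|_2^2>2\lambda_1\}$. The first lemma allows us to work with uncentred moments, although $\sigma$ may be much smaller than $\|\Sigma\|$.

\begin{Lemma}\label{lem:basic}
\begin{description}
\item{(a)} $\lambda_1^2\Pr(\mathcal E)\le\sigma^2$, and $\E\|X\|_2^2\inr{X,u}^2\IND_{\mathcal E}\le4\sigma^2$ for every $u\in S^{d-1}$.
\item{(b)} The matrix $W=(X\otimes X)\IND_{\mathcal E^c}$ satisfies $\E\|W-\E W\|_{\HS}^2\le17\sigma^2$.
\item{(c)} $m\lambda_{m+1}^2\le\sigma^2$ for every $m\ge1$.
\end{description}
\end{Lemma}

\begin{proof}
Put $\xi=\inr{X,e_1}$, $y=\|X\|_2^2-\xi^2$ and $U=\|(X\otimes X-\Sigma)e_1\|_2^2$. Then $\E U\le\sigma^2$ and
\[
U=\lambda_1^2+\xi^2(\|X\|_2^2-2\lambda_1)=(\xi^2-\lambda_1)^2+\xi^2y.
\]
Thus $U\ge\lambda_1^2$ on $\mathcal E$, which gives the first claim in (a). The second follows because $\|X\|_2^2\inr{X,u}^2\le2\|(X\otimes X-\Sigma)u\|_2^2+2\lambda_1^2$.

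For (b) it suffices to show that $\|W-\lambda_1e_1\otimes e_1\|_{\HS}^2\le17U$. On $\mathcal E$ the left-hand side is $\lambda_1^2\le U$. On $\mathcal E^c$ it equals $U+\|X\|_2^2\,y$. The last term is at most $4\xi^2y\le4U$ if $\xi^2\ge\lambda_1/2$, and at most $4\lambda_1^2\le16U$ otherwise.

For (c), let $m<d$ and let $P$ be the projection onto $\mathrm{span}(e_1,\dots,e_{m+1})$. By Jensen's inequality,
\[
(m+1)\sigma^2\ge\Tr\bigl(P\,\E(X\otimes X-\Sigma)^2\bigr)\ge\E\|PX\|_2^4-\sum_{i\le m+1}\lambda_i^2\ge\sum_{\substack{i,j\le m+1\\ i\ne j}}\lambda_i\lambda_j\ge m(m+1)\lambda_{m+1}^2.\qedhere
\]
\end{proof}

Replacing $K$ by $\min\{K,N\}$, we may assume that $K\le N$. Set $\ell=\ell(K)$ and $A=C_1\ell^2$, where the absolute constant $C_1$ is fixed in Stage 3. Let $n=\lceil32\log(1/\delta)+8\eta N\rceil$. If $C$ is large enough then $n\le N$, and by discarding at most half of the sample we may assume that $n$ divides $N$. At most $n/8$ points are corrupted. Since $A\lesssim\log N$, a large $C$ also ensures that $4A\le N$.

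\begin{framed}
{\bf The estimator $\hat\Sigma$}
\begin{itemize}
\item Split the given sample $X_1',\dots,X_N'$ into $n$ blocks $I_j$ of equal size. For $h>0$ and $u\in S^{d-1}$, let $q_h(u)$ be a median of the $n$ numbers
\[
\frac1{|I_j|}\sum_{i\in I_j}\inr{X_i',u}^2\IND_{\{\|X_i'\|_2^2\le h\}}.
\]
\item For $b>0$, let $\mathcal S_b$ be the set of symmetric matrices $S$ for which
\[
\sup_{u\in S^{d-1}}|q_h(u)-\inr{Su,u}|\le\frac{At}{N}\quad\text{whenever } t\ge b \text{ and } 2\|S\|+t\le h\le4\|S\|+3t.
\]
\item Let $\hat\Sigma$ be any matrix that lies in the closure of every nonempty $\mathcal S_b$.
\end{itemize}
\end{framed}

The sets $\mathcal S_b$ increase with $b$ and contain $0$ when $b$ is large. The next lemma shows that they are bounded, so $\hat\Sigma$ exists by compactness.

\begin{Lemma}\label{lem:diam}
If $S,S'\in\mathcal S_b$ then $\|S-S'\|\le2Ab/N$.
\end{Lemma}

\begin{proof}
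Assume that $\|S\|\le\|S'\|$. For $t=\max\{b,\|S'\|\}$, the level $h=2\|S'\|+t\le3t$ is admissible for both matrices, and so $\|S-S'\|\le2At/N$. If $t=b$ we are done. Otherwise $\|S-S'\|\le\|S'\|/2$, whence $\|S'\|\le2\|S\|$. In that case the pair $t=b$, $h=2\|S'\|+b$ is admissible for both matrices.
\end{proof}

It remains to find a small $b$ for which $\Sigma\in\mathcal S_b$ with high probability. For a random vector $Y$ with independent copies $Y_1,\dots,Y_N$, set
\[
Z(Y)=\sum_{i=1}^N\eps_iY_i\otimes Y_i,\qquad V(Y)=N\bigl\|\E\|Y\|_2^2\,Y\otimes Y\bigr\|.
\]
If $Y\in\R^D$ and $\|Y\|_2^2\le\beta$, the matrix Bernstein inequality \cite[Theorem 6.1.1]{Tropp15} gives
\begin{equation}\label{eq:bern}
\E\|Z(Y)\|\lesssim\sqrt{V(Y)\log(2D)}+\beta\log(2D).
\end{equation}
The proof rests on two improvements of \eqref{eq:bern}, which are established in Sections \ref{sec:reduce} and \ref{sec:low}.

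\begin{Lemma}\label{lem:reduce}
Let $K\ge2$, $s>0$, and let $Y\in\R^d$ satisfy $\|Y\|_2^2\le s$ and $V(Y)\le s^2$. Assume that for some orthonormal basis $(e_i)$ and every $m\ge1$,
\begin{equation}\label{eq:decay}
N\E\inr{Y,u}^4\le\frac{K^4s^2}{\sqrt m}\qquad\text{for all unit vectors } u\in F_m=\mathrm{span}(e_i:i>m).
\end{equation}
Then there is a deterministic orthogonal projection $P$ of rank at most $K^{C_2}$, where $C_2$ is an absolute constant, such that
\[
\E\|Z(Y)\|\lesssim s+\E\|Z(PY)\|.
\]
\end{Lemma}

\begin{Lemma}\label{lem:low}
Let $Y\in\R^D$ satisfy $\|Y\|_2^2\le\beta$. Let $\Gamma$ be the centred gaussian symmetric matrix for which $\E(\Tr B\Gamma)^2=N\E\inr{BY,Y}^2$ for all symmetric $B$. If $k\ge\max\{3,\log(2D)\}$, then
\[
\E\|Z(Y)\|\lesssim\sqrt{\frac{k}{\log k}}\,\E\|\Gamma\|+\frac{k}{\log k}\,\beta.
\]
\end{Lemma}

Let $v=\E\|G\|$ in part (1), and $v=\sigma+L^2\max_m\sqrt m\,\lambda_{m+1}$ in part (2). In both cases $\sigma\lesssim v$. We may assume that $v>0$, since otherwise the argument applies with an arbitrarily small positive $v$. From here on the $X_i$ are the uncorrupted points. Put
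\begin{equation}\label{eq:b}
\zeta=\sup_{u\in S^{d-1}}\E\Bigl|\frac1{|I_1|}\sum_{i\in I_1}\inr{X_i,u}^2-\inr{\Sigma u,u}\Bigr|\le R_X\sqrt{\frac nN},
\qquad b=\frac{v\sqrt N}{\ell}+\frac{N\zeta}{\ell^2}.
\end{equation}
In particular, $\sigma\sqrt N\lesssim v\sqrt N\le\ell b$. We will show that $\Sigma\in\mathcal S_b$ with probability at least $1-\delta$. By Lemma \ref{lem:diam}, on that event
\begin{equation}\label{eq:final}
\|\hat\Sigma-\Sigma\|\le\frac{2Ab}{N}=2C_1\Bigl(\frac{\ell v}{\sqrt N}+\zeta\Bigr),
\end{equation}
which is the assertion of the theorem.

\subsubsection*{{\bf Stage 1. A single truncation level}}

Define
\[
Y=X\min\Bigl\{1,\frac{\sqrt b}{\|X\|_2}\Bigr\}\IND_{\{\|X\|_2^2>8\lambda_1\}}.
\]
We claim that
\begin{equation}\label{eq:stage1}
\E\|Z(Y)\|\lesssim\ell^2b.
\end{equation}
By Lemma \ref{lem:basic}(a), $V(Y)\le4N\sigma^2$. Hence there is $s\sim\ell b$ for which $s\ge\max\{b,v\sqrt N,2\sigma\sqrt N\}$ and $V(Y)\le s^2$. To verify \eqref{eq:decay}, let $u\in F_m$ be a unit vector and recall that $\E\inr{X,u}^2\le\lambda_{m+1}\le\sigma/\sqrt m$.
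\begin{itemize}
\item If $K\ge L$, then $N\E\inr{Y,u}^4\le NL^4\lambda_{m+1}^2\le K^4s^2/m$.
\item If $K\ge N$, then $N\E\inr{Y,u}^4\le Nb\lambda_{m+1}\le\sqrt N s^2/\sqrt m$.
\item If $K\ge d$, then \eqref{eq:decay} follows from $N\E\inr{Y,u}^4\le V(Y)$ and $m<d$.
\item In part (2), $N\E\inr{Y,u}^4\le NL^4\lambda_{m+1}^2\le Nv^2/m\le s^2/m$.
\end{itemize}
Thus Lemma \ref{lem:reduce} applies, and it remains to bound $\E\|Z(PY)\|$. In part (2) the rank of $P$ is bounded by an absolute constant, and \eqref{eq:bern} suffices.

In part (1), let $\Gamma$ be the gaussian matrix associated with $Y$ as in Lemma \ref{lem:low}. For a symmetric $B$,
\[
\E\inr{BY,Y}^2\le\E\inr{BX,X}^2\IND_{\mathcal E}\le2\E(\Tr BG)^2+2\Pr(\mathcal E)(\Tr B\Sigma)^2.
\]
So the covariance of $\Gamma$ is dominated by that of $\sqrt{2N}(G+g\sqrt{\Pr(\mathcal E)}\,\Sigma)$, where $g$ is an independent standard gaussian variable. By Lemma \ref{lem:basic}(a),
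\[
\E\|P\Gamma P\|\le\E\|\Gamma\|\le\sqrt{2N}(\E\|G\|+\sigma)\lesssim\ell b.
\]
Lemma \ref{lem:low}, applied to $PY$ with $\beta=b$ and $k\sim\log K$, now yields \eqref{eq:stage1}.

\subsubsection*{{\bf Stage 2. All levels at once}}

Let $\mathcal F$ consist of the functions
\[
f(x)=\frac bt\inr{x,u}^2\IND_{\{\|x\|_2^2\le h\}},\qquad u\in S^{d-1},\quad t\ge b,\quad 2\lambda_1+t\le h\le4\lambda_1+3t.
\]
We claim that
\begin{equation}\label{eq:stage2}
\E\sup_{f\in\mathcal F}\Bigl|\sum_{i=1}^N(f(X_i)-\E f)\Bigr|\lesssim\ell^2b.
\end{equation}
Split each $f$ into three parts, according to whether $\|x\|_2^2$ lies in $[0,2\lambda_1]$, $(2\lambda_1,8\lambda_1]$ or $(8\lambda_1,\infty)$. On the first range the indicator equals $1$, and by Lemma \ref{lem:basic}(b) the contribution is at most $\sigma\sqrt{17N}$.

For the other two ranges, symmetrize, condition on the sample, and relabel it so that $\|X_i\|_2$ is nondecreasing. The indicator then selects an initial segment $\{1,\dots,r\}$. By L\'evy's inequality, followed by a second moment computation in the Hilbert--Schmidt norm, the second range contributes at most $4(N(8\lambda_1)^2\Pr(\mathcal E))^{1/2}\le32\sigma\sqrt N$.

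The third part vanishes unless $h>8\lambda_1$, and then $h\le h/2+3t$, that is, $h\le6t$. On this range $X_i\otimes X_i=a_iY_i\otimes Y_i$, where the numbers $a_i=\max\{1,\|X_i\|_2^2/b\}$ are nondecreasing and $a_r\le6t/b$. Summation by parts gives
\[
\frac bt\Bigl\|\sum_{i\le r}\eps_ia_iY_i\otimes Y_i\Bigr\|\le12\max_{r'\le N}\Bigl\|\sum_{i\le r'}\eps_iY_i\otimes Y_i\Bigr\|.
\]
By L\'evy's inequality the third range contributes at most $48\E\|Z(Y)\|$, and \eqref{eq:stage2} follows from \eqref{eq:stage1}.

\subsubsection*{{\bf Stage 3. The medians}}

For $f\in\mathcal F$ with parameters $(u,t,h)$, let $f^\circ=(b/t)\inr{\Sigma u,u}$ and let $\bar f_j$ be the average of $f(X_i)$ over $I_j$. Since $h\ge2\lambda_1+b$, Lemma \ref{lem:basic}(a) implies that
\[
0\le f^\circ-\E f\le\E\inr{X,u}^2\IND_{\{\|X\|_2^2>h\}}\le\frac{4\sigma^2}{b}\lesssim\frac{\ell^2b}{N}.
\]
Consequently $\E|\bar f_1-\E f|\le\zeta+8\sigma^2/b\lesssim\ell^2b/N$. By symmetrization, contraction and de-symmetrization over the blocks, and then by \eqref{eq:stage2},
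\[
\E\sup_{f}\frac1n\sum_{j=1}^n|\bar f_j-\E f|\le\sup_f\E|\bar f_1-\E f|+\frac8N\,\E\sup_f\Bigl|\sum_{i=1}^N(f(X_i)-\E f)\Bigr|\lesssim\frac{\ell^2b}{N}.
\]
Therefore, if $C_1$ is a large enough absolute constant, the random variable
\[
\Xi=\sup_{f\in\mathcal F}\frac1n\sum_{j=1}^n\min\Bigl\{1,\frac{|\bar f_j-f^\circ|}{Ab/N}\Bigr\}
\]
has mean at most $1/8$. Changing one block changes $\Xi$ by at most $1/n$. By the bounded differences inequality, $\Xi\le1/4$ with probability at least $1-e^{-n/32}\ge1-\delta$.

On that event, for every $f$, at least $3n/4$ of the blocks satisfy $|\bar f_j-f^\circ|\le Ab/N$. The corruption affects at most $n/8$ blocks, so a strict majority of the observed blocks still do. Multiplying by $t/b$ gives $|q_h(u)-\inr{\Sigma u,u}|\le At/N$ for all admissible $(u,t,h)$. Hence $\Sigma\in\mathcal S_b$, as required. \qed

\begin{Remark}\label{rem:trunc}
The weak variance enters \eqref{eq:final} only through $\zeta$. For any truncation $\tilde X=X\IND_{\{\|X\|_2\le\alpha\}}$ one has $\zeta\le R_{\tilde X}\sqrt{n/N}+2\|\Sigma-\E\tilde X\otimes\tilde X\|$. At the level $\alpha$ used in \cite{MZ}, the last term is dominated by the first term in Theorem \ref{thm:MZ} (see \cite[Lemma 2.1]{MZ}). Thus that theorem is recovered as well.
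\end{Remark}

\section{Proof of Lemma \ref{lem:reduce}}\label{sec:reduce}

By homogeneity we may assume that $s=1$. Throughout this section
\[
\hat\sigma^2=\Bigl\|\sum_{i=1}^N\|Y_i\|_2^2\,Y_i\otimes Y_i\Bigr\|.
\]
We divide the coordinates into blocks of rapidly growing size, and treat separately the part of $Z(Y)$ near the block diagonal and the part far from it.

\subsubsection*{{\bf Controlling sums of incoherent vectors}}

\begin{Lemma}\label{lem:walsh}
Let $x_1,\dots,x_M\in\R^D$ be nonzero, put $c_{ij}=|\inr{x_i,x_j}|/(\|x_i\|_2\|x_j\|_2)$, and for an integer $p\ge1$ let
\[
\kappa_p=\max_{|I|<p}\Bigl\|\sum_{i\notin I}\Bigl(1+\sum_{j\in I}c_{ij}\Bigr)\|x_i\|_2^2\,x_i\otimes x_i\Bigr\|.
\]
Then $\E\,\Tr\bigl(\sum_i\eps_ix_i\otimes x_i\bigr)^{2p}\le D(4\kappa_p)^p$.
\end{Lemma}

\begin{proof}
Expand $\psi\in L_2(\{-1,1\}^M;\R^D)$ in the Walsh basis, $\psi=\sum_I\psi_I\prod_{i\in I}\eps_i$. Multiplication by $Z=\sum_i\eps_ix_i\otimes x_i$ is the operator $a+a^*$, where
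\[
(a\psi)_I=\sum_{i\notin I}\inr{x_i,\psi_{I\cup\{i\}}}x_i.
\]
For $i\in J$ set $\omega(i,J)=\|x_i\|_2^2\sum_{j\in J}c_{ij}$. The matrix $\sum_{i\in J}x_i\otimes x_i/\omega(i,J)$ has the same nonzero eigenvalues as the Gram matrix of $(x_i/\|x_i\|_2)_{i\in J}$ with each row divided by its $\ell_1$ norm. Its norm is therefore at most $1$. By the Cauchy--Schwarz inequality, for $|I|<p$,
\[
\|(a\psi)_I\|_2^2\le\kappa_p\sum_{i\notin I}\frac{\inr{x_i,\psi_{I\cup\{i\}}}^2}{\omega(i,I\cup\{i\})}.
\]
If $\psi$ has degree at most $p$, summing over $I$ gives
\[
\|a\psi\|_{L_2}^2\le\kappa_p\sum_J\sum_{i\in J}\frac{\inr{x_i,\psi_J}^2}{\omega(i,J)}\le\kappa_p\|\psi\|_{L_2}^2.
\]
By duality, $a^*$ obeys the same bound on functions of degree at most $p-1$. Hence $\E\|Z^pu\|_2^2\le(4\kappa_p)^p$ for every fixed unit vector $u$, and we sum over an orthonormal basis.
\end{proof}

\begin{Lemma}\label{lem:block}
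Let $\alpha=1/1600$ and let $D$ be larger than a suitable absolute constant. Assume that $Y$ takes values in a space of dimension at most $D$, that $\|Y\|_2\le1$, $V(Y)\le1$, and $N\E\inr{Y,u}^4\le D^{-\alpha}$ for all unit vectors $u$. Then $\|Z(Y)\|\lesssim1+\hat\sigma$ with probability at least $1-D^{-\alpha/5}$.
\end{Lemma}

\begin{proof}
Let $p=\lceil\log D\rceil$ and $\theta=D^{-\alpha/4}$. Call a nonzero $Y_i$ \emph{short} if $\|Y_i\|_2^2\le\theta$ and \emph{long} otherwise. We apply Lemma \ref{lem:walsh} to the two families separately, conditionally on the sample. By Markov's inequality, each of the two sums has norm at most $2e\sqrt{\kappa_p}$, except with probability $De^{-2p}\le1/D$. It remains to estimate $\kappa_p$.

For the short vectors put $\hat\rho^2=\sup_{\|u\|_2=1}\sum_{i\ \rm short}\inr{Y_i,u}^4$. For a unit vector $u$ and $w_j=Y_j/\|Y_j\|_2$, the Cauchy--Schwarz inequality gives
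\[
\sum_{i\ \rm short}c_{ij}\|Y_i\|_2^2\inr{Y_i,u}^2=\sum_{i\ \rm short}\|Y_i\|_2|\inr{Y_i,u}|\cdot|\inr{Y_i,w_j}\inr{Y_i,u}|\le\hat\sigma\hat\rho.
\]
So $\kappa_p\le\hat\sigma^2+p\hat\sigma\hat\rho$. The function $t\mapsto t^2$ is $2\theta$-Lipschitz on $[0,\theta]$. By symmetrization, contraction and \eqref{eq:bern},
\[
\E\hat\rho^2\le D^{-\alpha}+8\theta\,\E\bigl\|Z(Y\IND_{\{\|Y\|_2^2\le\theta\}})\bigr\|\lesssim\theta\log D.
\]
Thus $p\hat\rho\le1$, and $\kappa_p\le\hat\sigma^2+\hat\sigma$, except with probability $O(D^{-\alpha/4}\log^3D)$.

Call two distinct long vectors \emph{neighbours} if $c_{ij}>1/p$; this forces $\inr{Y_j,w_i}^4>\theta^2/p^4$. Given a long $Y_i$, its expected number of neighbours is at most $p^4\theta^{-2}D^{-\alpha}\le D^{-\alpha/4}$. By independence, it has $\Delta=12/\alpha$ or more neighbours with conditional probability at most $D^{-\alpha\Delta/4}=D^{-3}$. The expected number of long vectors is at most $N\E\|Y\|_2^4/\theta^2\le D/\theta^2\le D^2$. Hence, except with probability $1/D$, every long vector has fewer than $\Delta$ neighbours, and then $\kappa_p\le(2+\Delta)\hat\sigma^2$ for this family.
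\end{proof}

\subsubsection*{{\bf Controlling the blocks near the diagonal}}

Let $d_0=\lceil K^{C_0}\rceil$, where $C_0\ge16$ is a large absolute constant, and let $d_{j+1}=d_j^{20}$. By \eqref{eq:decay},
\begin{equation}\label{eq:decay2}
N\E\inr{Y,u}^4\le m^{-1/4}\qquad\text{for } m\ge d_0 \text{ and unit vectors } u\in F_m.
\end{equation}
Let $\Pi_0$ project onto $\mathrm{span}(e_i:i\le d_0)$ and, for $j\ge1$, let $\Pi_j$ project onto $\mathrm{span}(e_i:d_{j-1}<i\le d_j)$. Put $P_j=\Pi_j+\Pi_{j+1}$ and $Q_j=\sum_{l\ge j+2}\Pi_l$. The projection in the statement of the lemma is $P=P_0$. Write
\[
Y_i\otimes Y_i=B_i+T_i+T_i^T,\qquad B_i=\sum_{|j-l|\le1}\Pi_l(Y_i\otimes Y_i)\Pi_j,\qquad T_i=\sum_jQ_j(Y_i\otimes Y_i)\Pi_j.
\]
The matrix $\sum_i\eps_iB_i$ consists of three block diagonals, so its norm is at most $3\max_j\|Z(P_jY)\|$. For $j\ge1$ the range of $P_j$ lies in $F_{d_{j-1}}$ and has dimension at most $d_{j+1}=d_{j-1}^{400}$. By \eqref{eq:decay2}, Lemma \ref{lem:block} applies to $P_jY$ with $D=d_{j+1}$. Note that projecting does not increase $V$ or $\hat\sigma$. If $C_0$ is large enough then $\sum_jd_{j+1}^{-\alpha/5}\le0.01$, and with probability at least $0.99$,
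\begin{equation}\label{eq:near}
\Bigl\|\sum_i\eps_iB_i\Bigr\|\lesssim\|Z(PY)\|+1+\hat\sigma.
\end{equation}

\subsubsection*{{\bf Controlling the blocks far from the diagonal}}

The point is that the ranges of the $T_i$ are almost orthogonal. Set $H=\sum_{i\ne i'}\|T_i^TT_{i'}\|_{\HS}^2$. By independence, $\E H\le\|N\E T_1T_1^T\|_{\HS}^2$. Moreover,
\[
N\E T_1T_1^T=\sum_jM_j,\qquad M_j=N\E\|\Pi_jY\|_2^2\,Q_jY\otimes Q_jY.
\]
Since $V(Y)\le1$, both $\Tr(M_j)$ and $N\E\|\Pi_jY\|_2^4$ are at most $N\E\|\Pi_jY\|_2^2\|Y\|_2^2\le d_j$. By the Cauchy--Schwarz inequality and \eqref{eq:decay2}, $\|M_j\|\le d_j^{1/2}d_{j+1}^{-1/8}=d_j^{-2}$. Hence $\|M_j\|_{\HS}\le d_j^{-1/2}$, and $\E H\le1$.

Let $T=\sum_i\eps_iT_i$. Averaging first over the signs,
\begin{equation}\label{eq:offdiag}
\E\Bigl\|T^TT-\sum_iT_i^TT_i\Bigr\|_{\HS}^2\le2\E H\le2.
\end{equation}
To bound $\sum_iT_i^TT_i$, fix a unit vector $u$ and use $T_i=Y_i\otimes Y_i-B_i-T_i^T$. Clearly $\sum_i\|(Y_i\otimes Y_i)u\|_2^2\le\hat\sigma^2$. With $u_l=\sum_{j:|j-l|\le1}\Pi_ju$,
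\[
\sum_i\|B_iu\|_2^2=\sum_l\sum_i\|\Pi_lY_i\|_2^2\inr{Y_i,u_l}^2\le\hat\sigma^2\sum_l\|u_l\|_2^2\le3\hat\sigma^2.
\]
Finally, $\sum_iT_iT_i^T$ has the same norm as the block matrix $(T_i^TT_{i'})_{i,i'}$. The diagonal blocks of the latter have norm at most $1$, because $\|T_i\|_{\HS}\le\|Y_i\|_2^2\le1$. Thus $\sum_i\|T_i^Tu\|_2^2\le1+\sqrt H$.

Altogether, $\|\sum_iT_i^TT_i\|\lesssim\hat\sigma^2+1+\sqrt H$. By \eqref{eq:offdiag} and Markov's inequality, with probability at least $0.99$,
\begin{equation}\label{eq:far}
\|T\|\lesssim1+\hat\sigma.
\end{equation}

\subsubsection*{{\bf End of the proof}}

Let $z=\E\|Z(Y)\|$. By symmetrization and the contraction principle, $\E\hat\sigma^2\le1+2z$. Combine \eqref{eq:near} and \eqref{eq:far} with Markov's inequality for $\hat\sigma^2$ and for $\|Z(PY)\|$. This gives
\[
\Pr(\|Z(Y)\|>t_0)\le0.04\qquad\text{for some}\quad t_0\lesssim\E\|Z(PY)\|+1+\sqrt z.
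\]
The Hoffmann-J{\o}rgensen inequality \cite[Proposition 6.8]{LT} states that if $S$ is a sum of independent symmetric terms of norm at most $1$ and $\Pr(\|S\|>t_0)\le1/24$, then $\E\|S\|\le6+6t_0$. Hence $z\lesssim\E\|Z(PY)\|+1+\sqrt z$, and the lemma follows. \qed

\section{Proof of Lemma \ref{lem:low}}\label{sec:low}

The $L_1$ and $L_2$ norms of $\|\Gamma\|$ are equivalent, so we may normalize $\E\|\Gamma\|^2=1$. Then $V(Y)=\|\E\Gamma^2\|\le1$. Put $\Lambda=\sqrt{k/\log k}$ and note that $\Lambda\ge k^{1/4}$. Increasing $\beta$ if necessary, we may assume that $\beta\ge1/\Lambda$, and we have to show that $\E\|Z(Y)\|\lesssim\Lambda^2\beta$.

\subsubsection*{{\bf Directions of large variance}}

Let $\tau=k^{-1/2}$, and let $u_1,\dots,u_m$ be a maximal orthonormal system with $N\E\inr{Y,u_j}^4>\tau$ for all $j$. The gaussian variables $g_j=\inr{\Gamma u_j,u_j}$ satisfy
\[
\E g_j^2>\tau,\qquad \E g_jg_l\ge0,\qquad \sum_l\E g_jg_l\le N\E\inr{Y,u_j}^2\|Y\|_2^2\le1.
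\]
So for each $j$ there are at most $2/\tau$ indices $l$ with $\E g_jg_l\ge\tau/2$. A greedy selection produces at least $m\tau/2$ indices, any two of which satisfy $\E(g_j-g_l)^2\ge\tau$. As $\E\max_jg_j\le1$, Sudakov's inequality yields $\log(m+1)\lesssim\sqrt k$. If $P$ is the projection onto the span of the $u_j$, then by \eqref{eq:bern},
\[
\E\|Z(PY)\|\lesssim k^{1/4}+\beta\sqrt k\lesssim\Lambda^2\beta.
\]

\subsubsection*{{\bf The remaining directions}}

Set $W=Y\otimes Y-PY\otimes PY$ and $\Gamma'=\Gamma-P\Gamma P$, so that $\|W\|\le\beta$ and $\E\|\Gamma'\|\le2$. For a unit vector $u$ one has $\inr{Wu,u}=\inr{Y,u-Pu}\inr{Y,u+Pu}$. By the maximality of the system and the Cauchy--Schwarz inequality,
\begin{equation}\label{eq:weak}
\E\inr{\Gamma'u,u}^2=N\E\inr{Wu,u}^2\le4\sqrt\tau=4k^{-1/4}.
\end{equation}
Let $(\nu_t)$ be an independent Poisson process of rate $N$, and let $S_t=\sum_{i\le\nu_t}\eps_iW_i$, where the $W_i$ are independent copies of $W$. Since $\Pr(\nu_1\ge N)\ge1/2$, we have $\E\|\sum_{i\le N}\eps_iW_i\|\le2\E\|S_1\|$.

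We compare $S_1$ with $\Gamma'$ by a continuous version of the argument in \cite{Tropp26}. Stahl's theorem \cite{Stahl} states that for symmetric matrices $M$ and $B$ there is a finite positive measure $\mu$ on $[-\|B\|,\|B\|]$ for which $\Tr\exp(M+rB)=\int e^{rx}d\mu(x)$ for all $r\in\R$. Fix $\theta>0$, put $\chi=e^{\theta\beta}$ and, with $\Gamma'$ independent of $(S_t)$, let
\[
M_t=\theta S_t+\theta\sqrt{\chi(1-t)}\,\Gamma',\qquad F(t)=\E\,\Tr\exp(M_t).
\]
Write $\phi(r)=\Tr\exp(M_t+r\theta W)$, with $W$ independent of $M_t$, and let $\mu$ be the corresponding random measure. The generators of the Poisson and gaussian parts give, for $0<t<1$,
\[
F'(t)=N\E\Bigl(\frac{\phi(1)+\phi(-1)}2-\phi(0)-\frac\chi2\phi''(0)\Bigr)=N\E\int\Bigl(\cosh x-1-\frac{\chi x^2}{2}\Bigr)d\mu(x)\le0,
\]
because $|x|\le\theta\beta$ on the support of $\mu$. Hence $F(1)\le F(0)$. By the symmetry of $S_1$, gaussian concentration for the largest eigenvalue of $\Gamma'$, and \eqref{eq:weak},
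\[
\E e^{\theta\|S_1\|}\le2F(0)\le2D\exp\bigl(2\theta\sqrt\chi+2\theta^2\chi k^{-1/4}\bigr).
\]
Choose $\theta=(\log k)/(8\beta)$, so that $\chi=k^{1/8}$. Jensen's inequality and $1/\beta\le\Lambda\le\Lambda^2\beta$ give
\[
\E\|S_1\|\le8\Lambda^2\beta+2k^{1/16}+\frac{k^{-1/8}\log k}{4\beta}\lesssim\Lambda^2\beta.
\]
Since $Z(Y)=Z(PY)+\sum_{i\le N}\eps_iW_i$, the proof is complete. \qed

\section{Proof of Theorem \ref{thm:lower}}

Let $e_1,\dots,e_d$ be the standard basis and set
\[
D=\lfloor K\rfloor,\qquad k=\log D,\qquad \mu=\frac{k}{4\log k},\qquad h=\sqrt{\frac N\mu}.
\]
For $j\le D$ define a symmetric law $P_j$ as follows. It gives mass $\mu/N$ to the pair $\pm\sqrt h\,e_j$, and mass $\mu/(kN)$ to the pair $\pm\sqrt h\,e_i$ for each $i\le D$, $i\ne j$. The rest of the mass is spread uniformly over $\{\pm e_i:i\le D\}$. As $D\le N$, that remainder is at least $1/2$ when $K_0$ is large.

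Under $P_j$ the matrix $X\otimes X$ is diagonal, and for $i\le D$,
\[
\E\inr{X,e_i}^2\ge\frac1{2D},\qquad \E\inr{X,e_j}^4\le2,\qquad \E\inr{X,e_i}^4\le\frac2k\quad(i\ne j).
\]
Hence $\E\inr{X,u}^4\le8D^2(\E\inr{X,u}^2)^2$ for every $u$, and $8D^2\le L^4$. Also, $G$ is diagonal and
\[
\E\|G\|\le\sqrt2+\sqrt{\frac{4\log(2D)}{k}}\le5.
\]
For $i\ne j$, the covariances of $P_i$ and $P_j$ are at distance $(1-1/k)h\mu/N\ge\frac12\sqrt{\mu/N}$. So an estimate whose error is less than $\frac14\sqrt{\mu/N}$ identifies $j$. On the other hand,
\[
\mathrm{KL}(P_i^{\otimes N}\,\|\,P_j^{\otimes N})=\mu(1-1/k)\log k\le k/4.
\]
By Fano's inequality, every rule for identifying $j$ errs under some $P_j$ with probability at least $1-(k/4+\log2)/k\ge1/2$. Since $\sqrt\mu\sim\ell(K)$, the theorem follows. \qed

\subsubsection*{{\bf Concluding remarks}}

Lemma \ref{lem:reduce} also applies to the empirical covariance, and shows that in the matrix Bernstein inequality the dimension can be replaced by $L$.

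\begin{Corollary}
If $X$ satisfies an $L_4-L_2$ norm equivalence with constant $L$, then
\[
\E\Bigl\|\frac1N\sum_{i=1}^NX_i\otimes X_i-\Sigma\Bigr\|\lesssim\sigma\sqrt{\frac{\log(2L)}{N}}+\frac{\log(2L)}{N}\,\E\max_{i\le N}\|X_i\|_2^2.
\]
In particular, $\sigma\lesssim\E\|G\|\lesssim\sigma\sqrt{\log(2L)}$.
\end{Corollary}

\begin{proof}
Let $\beta=2\E\max_i\|X_i\|_2^2$. The part of $X\otimes X$ on $\mathcal E^c$ is handled by Lemma \ref{lem:basic}(b). For $t\ge\beta$ one has $\Pr(\max_i\|X_i\|_2^2>t)\le1/2$, and so $N\Pr(\|X\|_2^2>t)\le2\Pr(\max_i\|X_i\|_2^2>t)$. Integrating, $N\E\|X\|_2^2\IND_{\{\|X\|_2^2>\beta\}}\le\beta$.

What remains is $Y=X\IND_{\{2\lambda_1<\|X\|_2^2\le\beta\}}$. As in Stage 1, Lemma \ref{lem:reduce} applies to $Y$ with $K=2L$ and $s=\beta+2\sigma\sqrt N$. Symmetrization and \eqref{eq:bern} for $PY$ give the first claim. For the second, multiply by $\sqrt N$, and use the central limit theorem and the fact that $\E\max_i\|X_i\|_2^2=o(\sqrt N)$.
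\end{proof}

Thus, for bounded $L$, the leading term in Theorem \ref{thm:main} is simply $\sigma/\sqrt N$. For isotropic $X$ the corollary gives the Bai--Yin rate $\sqrt{d/N}$, plus the contribution of the longest sample point, under exactly four moments. The logarithm-free bounds of this type in \cite{Tik,AZ} require $p>4$ moments.

The next example shows how large the gain over Theorem \ref{thm:AZ} can be.

\begin{Example}\label{ex}
Let $(g_0,g)$ be a standard gaussian vector in $\R\times\R^d$. Let $X$ equal $(g_0,0)$ or $(0,d^{-1/4}g)$, according to an independent fair coin. Then $L^4\le6$, $\|\Sigma\|=1/2$ and $\rk(\Sigma)=1+\sqrt d$. The matrix $\E\|X\|_2^2X\otimes X$ is diagonal with entries $3/2$ and $(d+2)/(2d)$, so $\sigma^2\le3/2$. At a constant confidence level, Theorem \ref{thm:AZ} guarantees an error of order $d^{1/4}/\sqrt N$, and only when $N\gtrsim\sqrt d$. Theorem \ref{thm:main} gives an error of order $1/\sqrt N$, for every $d$.
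\end{Example}

Two limitations should be noted. To obtain the optimal factor $\ell(L)$, the procedure must be given an upper bound on $L$. A bound that is accurate up to a fixed power suffices, but we do not know whether it can be dispensed with altogether. Also, as with the estimator of \cite{MZ}, we do not know how to compute $\hat\Sigma$ efficiently.

\end{document}
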